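\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{note}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ori}{\operatorname{or}}
\newcommand{\Fix}{\operatorname{Fix}}

\begin{document}

\title{The realization problem for the Thurston polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study which polytopes are dual unit balls of Thurston norms. Thurston proved that every symmetric lattice polygon whose vertices are congruent modulo two occurs. We show that the corresponding statement is false in every dimension $n \ge 9.$ The reason is a family of congruences satisfied by all Thurston norms, which we find by comparing the taut decompositions belonging to different faces of the polytope. For each prime $p \ge 5,$ we obtain an explicit polytope whose $k$-th multiple can be realized only if $p$ divides $k.$ On the other hand, every rational polyhedral norm has a multiple which is the Thurston norm of a closed hyperbolic three-manifold. So every shape occurs, but not at every scale.
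\end{abstract}

\maketitle

\section{Introduction}

The Thurston norm of a compact oriented three-manifold $M$ is a semi-norm $x_M$ on $H_2(M,\partial M;\R),$ introduced in \cite{Thurston}. It measures the least complexity of an embedded surface in a homology class. Its dual unit ball $P(M),$ which we call the Thurston polytope, is a centrally symmetric polytope with integral vertices. These vertices are congruent to each other modulo two. We say that a polytope with these properties is \emph{admissible}.

Gabai \cite{Gabai} used sutured manifold decompositions to show that norm minimizing surfaces are leaves of taut foliations. Ozsv\'ath and Szab\'o \cite{OSz} proved that Heegaard Floer homology determines the Thurston polytope of a closed manifold. Juh\'asz \cite{polytope} then attached a polytope to every taut, strongly balanced sutured manifold, and showed that taut decompositions correspond to faces of it.

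It is much less clear which polytopes occur. Thurston \cite[Section 4]{Thurston} realized every admissible polygon. Whether every admissible polytope of higher dimension is a Thurston polytope has remained open; the question is stated in this form by Sane \cite{Sane}, and the realization problem is also discussed in Kitayama's survey \cite{Kitayama}. Sane realized a family of polytopes that come from intersection norms on surfaces. Cigna \cite{Cigna} realized, with respect to a rational basis, every norm that is a sum of absolute values of rational linear forms. He also showed that the decomposition into cones given by any rational polyhedral norm is refined by that of some Thurston norm. As far as we know, no obstruction beyond admissibility has been found, and the problem has been open even up to scale.

Our main result answers the question in the negative.

\begin{mainthm} \label{thm:no}
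For every prime $p \ge 5,$ there is a norm $x_p$ on a lattice $\Lambda_p$ of rank $p+4$ with the following properties.
\begin{enumerate}
\item For every integer $k \ge 1,$ the dual unit ball of $kx_p$ is admissible.
\item If $M$ is a compact oriented three-manifold and $\iota \colon \Lambda_p \to H_2(M,\partial M)$ is a homomorphism with $x_M \circ \iota = kx_p,$ then $p$ divides $k.$
\end{enumerate}
Consequently, in every dimension $n \ge 9,$ there are infinitely many admissible polytopes that are not Thurston polytopes.
\end{mainthm}

The examples are simple. For $p=5,$ the polytope is the convex hull of $114$ of the vertices of a nine-dimensional cube. In Corollary \ref{cor:cube}, we deduce that the norm $2\max_i |a_i|$ on $\Z^{57}$ is not a Thurston norm either.

The obstruction is arithmetic, and our second result says that the shape of the polytope is never an obstruction.

\begin{mainthm} \label{thm:yes}
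Let $n \ge 2,$ and let $x$ be a norm on $\R^n$ whose unit ball is a polytope with rational vertices. Then there is an integer $k_0 \ge 1$ with the following property. For every positive multiple $k$ of $k_0,$ there are a closed oriented hyperbolic three-manifold $M$ and an isomorphism $H_2(M) \cong \Z^n$ under which $x_M = kx.$
\end{mainthm}

The proof of Theorem \ref{thm:no} follows \cite{polytope} in relating faces to taut decompositions, although it does not need holomorphic curves. To prove that two opposite faces of his polytope are distinct, Juh\'asz represents them by taut decompositions, takes the double curve sum of the two surfaces, and splits it into the level surfaces of a function that counts intersections with paths; see the proof of \cite[Theorem 6.1]{polytope}. We compare many faces at once. They are all obtained from one collection of surfaces by reversing some of the orientations.

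More precisely, let $\alpha_1,\dots,\alpha_r \in H_2(M,\partial M),$ where $r \ge 3.$ We call a sign vector $\sigma \in \{\pm 1\}^r$ \emph{additive} if
$$x_M(\sigma_1\alpha_1 + \dots + \sigma_r\alpha_r) = x_M(\alpha_1) + \dots + x_M(\alpha_r).$$
A set $\Sigma \subset \{\pm 1\}^r$ is \emph{full} if the projection of $\Sigma \cup -\Sigma$ to any three coordinates is onto. A function on $\Sigma$ is \emph{local} if it is a sum of $\Z[1/2]$-valued functions, each of which depends on at most three coordinates. Theorem \ref{thm:no} follows from the next result by a count modulo $p.$

\begin{mainthm}[Locality] \label{thm:local}
Let $M$ be a compact oriented three-manifold, and let $\Sigma$ be a full set of sign vectors that are additive for $\alpha_1,\dots,\alpha_r \in H_2(M,\partial M).$ Suppose that $y_1,\dots,y_r \in \Q$ and that the class $\eta = \sum y_j\alpha_j$ is integral. Then
$$f(\sigma) = \sum_{j=1}^r y_j\, \sigma_j\, x_M(\alpha_j)$$
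is a local function on $\Sigma.$
\end{mainthm}

The content of the theorem is that the odd denominators of the $y_j$ can be removed, at the price of terms in three variables. Here is the reason. Each $\sigma \in \Sigma$ determines a face of $P(M),$ hence a taut decomposition and a taut foliation, and $f(\sigma)$ is the value on $\eta$ of the corresponding Euler class. A level function assembles $\eta$ from pieces of norm minimizing surfaces $S_j$ representing the $\alpha_j.$ We show that the pieces of $S_j$ contribute a multiple of $\sigma_j,$ and that the contributions of the triple points are local.

For Theorem \ref{thm:yes}, we first build a two-complex containing one surface for each facet of the desired polytope. We then fill in a thickening of it by pieces that have no essential surfaces of small complexity. As with the reduced and horizontally prime manifolds of \cite{polytope}, this forces any competing surface out of the pieces, and its complexity can be read off from the two-complex.

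Several ideas are borrowed from other papers. The way we position surfaces comes from the work of Freedman, Hass and Scott \cite{FHS} and the one-line property of \cite{HS}. Rigidity of extremal Euler classes was used to study faces of a norm by Calegari \cite{Calegari}. The count modulo $p$ is of the type used by Heged\H{u}s \cite{Hegedus}. We were led to expect a divisibility obstruction by the results of Engel, de Gaay Fortman and Schreieder \cite{EGS} on matroids and curves in abelian varieties. The construction for Theorem \ref{thm:yes} has analogues in the homogenization of lattice energies \cite{BK}, and in the passage from weighted graphs to manifolds in \cite{Bao}.

In Section \ref{sect:polytope}, we reduce Theorem \ref{thm:local} to a class of closed manifolds. Section \ref{sect:circle} associates a circle action to each face, and Section \ref{sect:position} uses these actions to restrict the way the surfaces intersect. Theorem \ref{thm:local} is proved in Section \ref{sect:local}, and Theorem \ref{thm:no} in Section \ref{sect:examples}. Finally, we prove Theorem \ref{thm:yes} in Section \ref{sect:realize}, which can be read on its own.

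\section{The Thurston polytope} \label{sect:polytope}

We begin by recalling the facts about the Thurston norm that we need. For details, see \cite{Thurston} and \cite{Kitayama}.

\begin{note}
Three-manifolds and surfaces in them are compact and oriented, apart from universal covers. Homology has integer coefficients unless we indicate otherwise. We identify $H_2(M,\partial M)$ with $H^1(M),$ so a class can be restricted to a submanifold and evaluated on $\pi_1(M).$
\end{note}

\begin{defn}
For a surface $S,$ let $\chi_-(S)$ be the sum of $\max\{0,-\chi(S_*)\}$ over the components $S_*$ of $S.$ For $\alpha \in H_2(M,\partial M),$ let $x_M(\alpha)$ be the minimum of $\chi_-(S)$ over all properly embedded surfaces representing $\alpha.$ This extends to a semi-norm on $H_2(M,\partial M;\R),$ whose dual unit ball is $P(M).$ The face of $P(M)$ belonging to $\alpha$ is
$$P_\alpha(M) = \{\, v \in P(M) \colon \langle v,\alpha \rangle = x_M(\alpha) \,\}.$$
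\end{defn}

A sign vector $\sigma$ is additive if and only if the faces $P_{\sigma_j\alpha_j}(M)$ have a common point. In this case,
\begin{equation} \label{eqn:cone}
x_M\Big(\sum n_j\sigma_j\alpha_j\Big) = \sum n_j\, x_M(\alpha_j) \quad \text{whenever } n_1,\dots,n_r \ge 0.
\end{equation}

The following properties are standard. The first three are proved by cutting a norm minimizing surface along the spheres, disks, or incompressible surfaces in question; for (3), see \cite[Proposition 3.5]{EN}.

\begin{lem} \label{lem:standard}
Let $\alpha \in H^1(M).$
\begin{enumerate}
\item If $M'$ is obtained by cutting $M$ along spheres and disks, and capping off boundary spheres, then $x_M(\alpha) = x_{M'}(\alpha|M').$
\item Suppose that $M$ is irreducible with non-empty incompressible boundary. If $D\alpha$ is the pull-back of $\alpha$ to the double $DM,$ then $x_{DM}(D\alpha) = 2x_M(\alpha).$
\item If $M$ is irreducible and $M'$ is obtained by cutting $M$ along incompressible tori, then $x_M(\alpha) = x_{M'}(\alpha|M').$
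\item If $M$ is Seifert fibred, then $x_M = |\varphi|$ for some homomorphism $\varphi \colon H^1(M) \to \Z.$ If the interior of $M$ is hyperbolic of finite volume, then $x_M$ is a norm.
\end{enumerate}
\end{lem}

\begin{defn} \label{defn:prepared}
We say that $(M,\alpha_1,\dots,\alpha_r)$ is \emph{prepared} if the $\alpha_j$ are not all zero and the following hold.
\begin{enumerate}
\item $M$ is closed, connected and irreducible, and all its JSJ pieces are hyperbolic.
\item On each non-separating incompressible torus, some $\alpha_j$ is non-zero.
\item Each $\alpha_j$ is represented by a possibly empty surface $S_j$ with $-\chi(S_j) = x_M(\alpha_j),$ all of whose components have negative Euler characteristic.
\end{enumerate}
\end{defn}

The surfaces in (3) are incompressible, as a compression would decrease $\chi_-.$

\begin{prop} \label{prop:reduce}
If Theorem \ref{thm:local} holds in the prepared case, then it holds in general.
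\end{prop}

\begin{proof}
Suppose that $M$ is cut into pieces as in part (1) or (3) of Lemma \ref{lem:standard}. By the triangle inequality, a sign vector that is additive in $M$ is additive in each piece. Furthermore, $f$ is the sum of the corresponding functions of the pieces. Doubling preserves additivity and multiplies $f$ by two. So we can assume first that $M$ is closed and irreducible, and then, by geometrization, that $M$ is Seifert fibred or hyperbolic of finite volume.

In the Seifert fibred case, write $x_M = |\varphi|.$ For an additive $\sigma,$ the non-zero numbers among the $\sigma_j\varphi(\alpha_j)$ have the same sign. Since $\Sigma$ is full, $\varphi(\alpha_j) \neq 0$ for at most one $j.$ Hence either $f = 0,$ or $f(\sigma) = \pm\varphi(\eta)\sigma_j$ with a fixed sign. Both functions are local.

Now let $M$ be hyperbolic. We can assume that some $\alpha_j$ is non-zero. To each boundary torus on which every $\alpha_j$ vanishes, glue a figure-eight knot exterior, and call the result $M'.$ The classes $\alpha_j$ and $\eta$ extend by zero to $M',$ and the norms of their linear combinations do not change. As the gluing tori separate, Lemma \ref{lem:standard} shows that $x_{M'}$ is a norm. So every surface in $M'$ with $\chi_- = 0$ is null-homologous, and such components can be discarded from norm minimizing surfaces. If $M'$ is closed, then it is prepared. Otherwise $DM'$ is prepared, because each of its non-separating incompressible tori is isotopic to a component of $\partial M'.$
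\end{proof}

From here until the end of Section \ref{sect:local}, we fix $M,$ $\alpha_j,$ $\Sigma$ and $\eta$ as in Theorem \ref{thm:local}, and assume that we are in the prepared case.

\section{Faces and actions on the circle} \label{sect:circle}

For three points of an oriented circle, let $\ori(z_0,z_1,z_2)$ be $1$ if they are positively ordered, $-1$ if they are negatively ordered, and $0$ if two of them coincide. We extend $\ori$ to triples of probability measures by integration. It is an alternating cocycle.

\begin{defn} \label{defn:euler}
Let $G = \pi_1(M)$ act on $S^1$ preserving the orientation. Triangulate $M,$ and assign a probability measure on $S^1$ to each vertex of the universal cover $\widetilde{M},$ in a $G$-equivariant way. Applying $\ori$ to the vertices of each triangle gives a two-cocycle on $M.$ Its class does not depend on the choices, and we denote it by $2e \in H^2(M;\R).$
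\end{defn}

Up to a sign convention, $e$ is the Euler class of the action. The same definition applies to a closed surface $S$ with $\chi(S) < 0.$ The action of $\pi_1(S)$ on its circle at infinity has $\langle e,[S] \rangle = -\chi(S),$ and the Milnor--Wood inequality says that $|\langle e,[S] \rangle| \le -\chi(S)$ for any action. By Matsumoto's theorem \cite{Matsumoto}, the equality $\langle e,[S] \rangle = -\epsilon\chi(S)$ holds for $\epsilon \in \{\pm 1\}$ if and only if there is an equivariant, continuous, monotone map of degree $\epsilon$ from $S^1$ onto the circle at infinity. See \cite{Ghys} for background.

\begin{note}
A \emph{plane} is a component $A$ of the preimage of some $S_j$ in $\widetilde{M}.$ We write $G_A$ for its stabilizer and $\partial A$ for its oriented circle at infinity. For $\sigma \in \Sigma,$ we put $\sigma_A = \sigma_j.$ A non-trivial $g \in G_A$ has an attracting fixed point $g^+$ and a repelling fixed point $g^-$ on $\partial A.$

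Two non-trivial elements of $G$ are \emph{coaxial} if they have a common non-trivial power. Coaxial elements of $G_A$ have the same fixed points on $\partial A.$ If $g,g' \in G_A$ are not coaxial, then their pairs of fixed points are disjoint. We then say that they are \emph{linked} or \emph{unlinked} in $A,$ according to whether these pairs separate each other.
\end{note}

\begin{prop} \label{prop:action}
For each $\sigma \in \Sigma,$ there is an orientation preserving action of $G$ on $S^1$ whose class $e_\sigma$ satisfies $\langle e_\sigma,\eta \rangle = f(\sigma).$ Moreover, there is a $G$-equivariant family of continuous monotone maps $h_A \colon S^1 \to \partial A,$ one for each plane $A,$ such that $h_A$ has degree $\sigma_A.$
\end{prop}

\begin{proof}
There are finitely many isotopy classes of incompressible tori in $M.$ So we can choose positive integers $n_j$ such that $\beta = \sum n_j\sigma_j\alpha_j$ is non-zero on each non-separating one. Let $R$ be an incompressible norm minimizing surface representing $\beta,$ such that no union of its components is null-homologous. Decomposing along $R$ gives a taut sutured manifold. By \cite[Theorem 5.5]{Gabai}, $M$ has a co-oriented taut foliation of finite depth in which $R$ is a union of leaves.

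No leaf is a sphere, since $M$ is irreducible. No leaf is a torus, since such a leaf would be incompressible and non-separating, and $\beta$ would vanish on it. In a foliation of finite depth, every non-compact leaf spirals towards a compact one, so every invariant transverse measure is supported on compact leaves. Hence all such measures have negative Euler characteristic. By Candel's theorem \cite{Candel}, there is a metric in which all leaves are hyperbolic. A taut foliation with hyperbolic leaves has a universal circle \cite[Section 6]{CD}. This is a circle with an orientation preserving $G$-action, together with an equivariant family of monotone degree one maps onto the circles at infinity of the leaves in $\widetilde{M}.$

Let $e_\sigma$ be the class of this action. As $R$ consists of leaves, equation \ref{eqn:cone} gives
$$\sum n_j\sigma_j \langle e_\sigma,[S_j] \rangle = \langle e_\sigma,[R] \rangle = -\chi(R) = -\sum n_j\chi(S_j).$$
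The Milnor--Wood inequality now forces $\langle e_\sigma,[S] \rangle = -\sigma_j\chi(S)$ for every component $S$ of $S_j.$ In particular, $\langle e_\sigma,\eta \rangle = f(\sigma).$ Matsumoto's theorem provides $h_A$ for one plane in each $G$-orbit, and we define the others by equivariance.
\end{proof}

\begin{note}
Fix $\sigma \in \Sigma,$ and let $\Fix(g)$ be the fixed set of $g \in G$ on $S^1.$ For a non-trivial $g \in G_A,$ let
$$I_A^\pm(g) = h_A^{-1}(g^\pm).$$
These are two disjoint closed arcs, possibly points. They are invariant under $g,$ so their endpoints are fixed. On the two remaining open arcs, $g$ moves every point away from $I_A^-(g)$ and towards $I_A^+(g).$ Thus $\Fix(g) \subset I_A^+(g) \cup I_A^-(g),$ and the forward orbit of a point outside $I_A^-(g)$ accumulates only in $I_A^+(g).$ All these objects depend on $\sigma.$
\end{note}

The next lemma is immediate from this description. It allows us to read off $\sigma_A$ from the action alone.

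\begin{lem} \label{lem:direction}
Suppose that $g,g' \in G_A$ are unlinked in $A.$ Then $\Fix(g')$ lies in a single component of $S^1 \setminus \Fix(g).$ The direction in which $g$ moves this component is $\sigma_A$ times a sign that does not depend on $\sigma.$
\end{lem}

\begin{lem} \label{lem:coaxial}
Let $A$ and $B$ be planes over $S_a$ and $S_b,$ where $a \neq b.$ Then any two non-trivial elements of $G_A \cap G_B$ are coaxial.
\end{lem}

\begin{proof}
Suppose that $g,u \in G_A \cap G_B$ are not coaxial. For large $m,$ the fixed points of $u^mgu^{-m}$ are close to $u^+$ on both $\partial A$ and $\partial B.$ So $g$ and $u^mgu^{-m}$ are unlinked in both planes. By Lemma \ref{lem:direction}, the product $\sigma_a\sigma_b$ is constant on $\Sigma.$ This is impossible because $\Sigma$ is full.
\end{proof}

\section{How the surfaces intersect} \label{sect:position}

Isotope $S_1,\dots,S_r$ into general position such that the pair
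$$(\text{number of triple points},\ \text{number of double curves})$$
is lexicographically minimal. Here a double curve is a component of some $S_a \cap S_b$ with $a \neq b.$

\begin{lem} \label{lem:oneline}
Two distinct planes are either disjoint, or intersect in a single properly embedded line.
\end{lem}

\begin{proof}
We first show that no double curve is null-homotopic. By incompressibility, such a curve bounds a disk in each of the two surfaces containing it. To any disk that arises in this way, assign the number of triple points and the number of double curves contained in its interior. Choose a disk $D$ for which this pair is lexicographically minimal. Say $D \subset S_a$ and $\partial D \subset S_a \cap S_b,$ and let $D' \subset S_b$ be the disk with the same boundary. By minimality, the interior of $D$ misses $S_b.$ As $M$ is irreducible, replacing $D'$ by a push-off of $D$ changes $S_b$ by an isotopy. If there is a triple point on $\partial D,$ then the number of triple points drops. If there is none, then every double curve meeting the interior of $D$ or $D'$ is contained in that interior. In this case the complexity drops as well, by the choice of $D$ and because $\partial D$ disappears. This is a contradiction.

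So the intersection of two planes $A$ and $B,$ lying over $S_a$ and $S_b,$ is a union of lines. Suppose that there are two of them. By Lemma \ref{lem:coaxial}, they have the same endpoints on $\partial A.$ The strip between them in $A$ meets the preimage of $S_b$ in finitely many parallel lines. Crossing this strip gives a path in the tree dual to the preimage of $S_b,$ and this path passes twice through the edge $B.$ So it backtracks, which means that two consecutive lines lie on the same plane.

Hence there is an incompressible annulus $E \subset S_a$ with $E \cap S_b = \partial E,$ whose spanning arc is homotopic into $S_b$ relative to its endpoints. By \cite[Section 5]{Waldhausen}, $E$ is parallel to an annulus $E' \subset S_b.$ Passing to an innermost such pair, we can assume that the interior of the solid torus between $E$ and $E'$ misses $S_a \cup S_b.$ Exchange $E$ and $E',$ and separate the new surfaces along $\partial E.$ This changes $S_a$ and $S_b$ by isotopies. It removes the triple points on $\partial E$ and creates none. If there are no triple points on $\partial E,$ then it decreases the number of double curves by two. Again, this contradicts minimality.
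\end{proof}

From now on, a \emph{line} is a non-empty intersection of two distinct planes. Orient the double curves arbitrarily. The stabilizer of a line $\ell$ is generated by an element $g_\ell$ that translates $\ell$ forwards and preserves both planes containing it. We call lines coaxial, linked, or unlinked if the elements $g_\ell$ are. Note that two distinct lines lie in at most one common plane.

\begin{lem} \label{lem:triple}
The three lines through a triple point of $\widetilde{M}$ are either pairwise coaxial, or pairwise linked.
\end{lem}

\begin{proof}
Let the lines be $\ell_1 = A \cap B,$ $\ell_2 = B \cap C,$ and $\ell_3 = C \cap A,$ and write $g_i = g_{\ell_i}.$ If $g_1$ and $g_3$ are coaxial, then a power of $g_1$ lies in $G_B \cap G_C,$ so $g_2$ is coaxial with them by Lemma \ref{lem:coaxial}. Hence we can assume that no two of the lines are coaxial. Any two of them intersect in the same finite set $A \cap B \cap C,$ and they are linked if and only if this set has odd cardinality. So it remains to exclude that they are pairwise unlinked.

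Suppose that they are. By Lemma \ref{lem:direction}, each of $\Fix(g_2)$ and $\Fix(g_3)$ lies in one component of $S^1 \setminus \Fix(g_1).$ For one of the two values of $\sigma_A\sigma_B,$ the element $g_1$ moves these components in opposite directions, so they are different. Similarly, for one value of $\sigma_B\sigma_C,$ the sets $\Fix(g_1)$ and $\Fix(g_3)$ lie in different components of $S^1 \setminus \Fix(g_2).$ Since $\Sigma$ is full, some $\sigma \in \Sigma$ has both properties. Let $J$ be the component of $S^1 \setminus \Fix(g_1)$ containing $\Fix(g_2).$ By the first property, the arc $S^1 \setminus J$ contains $\Fix(g_1) \cup \Fix(g_3).$ It also misses $\Fix(g_2),$ contradicting the second property.
\end{proof}

Accordingly, we call a triple point \emph{coaxial} or \emph{linked}.

\begin{defn}
A line is \emph{active} if it contains a linked triple point, and \emph{inactive} otherwise.
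\end{defn}

\begin{lem} \label{lem:active}
Suppose that the lines $A \cap B$ and $A \cap C$ are coaxial, and that $A \cap B \cap D$ contains a linked triple point. Then so does $A \cap C \cap D.$ In particular, the three lines through any triple point are either all active or all inactive.
\end{lem}

\begin{proof}
The line $A \cap D$ is linked with $A \cap B,$ and hence with $A \cap C.$ So it intersects $A \cap C,$ and the resulting triple point is linked by Lemma \ref{lem:triple}.
\end{proof}

An element $g_\ell$ may have many fixed points on $S^1,$ so its attracting arcs with respect to the two planes through $\ell$ can be different. We need to know that they overlap.

\begin{lem} \label{lem:overlap}
Let $\ell = A \cap B$ be active and let $\sigma \in \Sigma.$ Then both $I_A^+(g_\ell) \cap I_B^+(g_\ell)$ and $I_A^-(g_\ell) \cap I_B^-(g_\ell)$ contain a fixed point of $g_\ell.$
\end{lem}

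\begin{proof}
Choose a linked triple point on $\ell = \ell_1,$ and use the notation of the proof of Lemma \ref{lem:triple}. The open arcs $U_A = S^1 \setminus I_A^-(g_1)$ and $U_B = S^1 \setminus I_B^-(g_1)$ contain $\Fix(g_3)$ and $\Fix(g_2),$ respectively. Since $g_2$ and $g_3$ are linked in $C,$ two points of $\Fix(g_2)$ separate two points of $\Fix(g_3).$ So $U_A \cap U_B \neq \emptyset.$ The forward $g_1$-orbit of a point of $U_A \cap U_B$ accumulates in $I_A^+(g_1) \cap I_B^+(g_1).$ Thus this intersection is non-empty. It contains an endpoint of one of the two arcs, and such a point is fixed. For the other statement, replace $g_1$ by its inverse.
\end{proof}

\section{Locality of the Euler class} \label{sect:local}

We are going to evaluate $e_\sigma$ on a cycle that represents $\eta$ and lies in $X = S_1 \cup \dots \cup S_r.$ Triangulate $M$ such that the $S_j$ are subcomplexes. After subdividing, we can assume that the closed stars of the triple points are disjoint balls, each meeting $X$ in three disks like the coordinate planes. Orient the triangles of $X$ as parts of the $S_j.$

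\begin{lem} \label{lem:cycle}
The class $\eta$ is represented by a cycle $\sum n_\tau\tau,$ where $\tau$ runs over the triangles of $X$ and $n_\tau \in \Z.$
\end{lem}

\begin{proof}
Fix a point $z_0 \in \widetilde{M}$ outside the planes. For any other such point $z,$ let $u_j(z)$ be the algebraic intersection number of the preimage of $S_j$ with a path from $z_0$ to $z.$ Then $u_j(gz) = u_j(z) + \alpha_j(g)$ for $g \in G.$ Since $\eta$ is integral, the level function $\psi = \lfloor \sum y_ju_j \rfloor$ satisfies $\psi(gz) = \psi(z) + \eta(g).$ Let $n_\tau$ be the jump of $\psi$ across a lift of $\tau.$ These jumps form a cycle, and its intersection number with the loop $g$ is $\eta(g).$
\end{proof}

Next we attach a \emph{label} to each vertex $v$ of the preimage of $X.$ We do this equivariantly and independently of $\sigma.$
\begin{enumerate}
\item If $v$ lies on a line, then its label is a line through $v.$
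\item If $v$ lies on only one plane $A$ and belongs to the star of a triple point, then its label is one of the two lines of $A$ through that triple point.
\item Every other vertex is called \emph{free}, and is its own label.
\end{enumerate}
The \emph{labels of a plane} $A$ are the lines and the free vertices that lie in $A.$ To each label $l$ of $A,$ we assign a point $\xi_A(l) \in \partial A.$ For a line, this is its forward endpoint. For the free vertices, we make an equivariant choice of distinct points that are not endpoints of lines. This is possible since only countably many choices are excluded for each orbit. The points $\xi_A(l)$ do not depend on $\sigma.$

Now fix $\sigma \in \Sigma.$ We equivariantly assign a probability measure $m(l)$ on $S^1$ to every label, identifying points with point masses.
\begin{enumerate}
\item For a free vertex $v \in A,$ let $m(v)$ be a point of $h_A^{-1}(\xi_A(v)).$
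\item For an active line $\ell = A \cap B,$ let $m(\ell)$ be a fixed point of $g_\ell$ in $I_A^+(g_\ell) \cap I_B^+(g_\ell).$ This exists by Lemma \ref{lem:overlap}.
\item For an inactive line $\ell,$ let $m(\ell)$ be a measure supported on $\Fix(g_\ell),$ chosen such that coaxial inactive lines get the same measure.
\end{enumerate}
To see that (3) is possible, note that coaxial elements which have fixed points on $S^1$ have the same fixed set. So $\Fix(g_\ell)$ is preserved by the stabilizer of the coaxiality class of $g_\ell,$ which is the commensurator of $\langle g_\ell \rangle.$ The group $G$ is torsion free and hyperbolic relative to its JSJ torus subgroups \cite{Dahmani}, hence this commensurator is Abelian. Therefore it preserves a probability measure on $\Fix(g_\ell).$

Suppose that $\ell$ and $\ell'$ are distinct active lines of a plane $A$ with $\xi_A(\ell) = \xi_A(\ell').$ Then $m(\ell)$ and $m(\ell')$ lie in the same arc $I_A^+(g_\ell).$ Let $\lambda(\ell,\ell')$ be $1,$ $0,$ or $-1$ according to whether $m(\ell)$ precedes, equals, or follows $m(\ell')$ in this arc. For all other pairs of labels, let $\lambda = 0.$ Define
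$$c_\sigma(l_0,l_1,l_2) = \ori(m(l_0),m(l_1),m(l_2)) - \lambda(l_0,l_1) - \lambda(l_1,l_2) - \lambda(l_2,l_0).$$
This is a $G$-invariant alternating cocycle on triples of labels. For a triangle $\tau$ of $X,$ let $c_\sigma(\tau)$ be its value on the labels of the vertices of a lift of $\tau.$ As $\lambda$ only contributes a coboundary, Definition \ref{defn:euler} and Proposition \ref{prop:action} give
\begin{equation} \label{eqn:sum}
2f(\sigma) = \sum_\tau n_\tau\, c_\sigma(\tau).
\end{equation}

\begin{lem} \label{lem:planar}
For a label $l$ of the plane $A,$ let $\mu_A(l)$ be the push-forward of $m(l)$ under $h_A.$ Then any three labels of $A$ satisfy
$$c_\sigma(l_0,l_1,l_2) = \sigma_A \cdot \ori(\mu_A(l_0),\mu_A(l_1),\mu_A(l_2)).$$
Furthermore, $\mu_A(l) = \xi_A(l)$ unless $l$ is an inactive line, in which case $\mu_A(l)$ is supported on the two endpoints of $l.$
\end{lem}

\begin{proof}
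The last sentence holds by construction. For the formula, we can assume that the three labels are distinct. If the measures $\mu_A(l_i)$ have disjoint supports, then the terms $\lambda$ vanish, and the formula holds because $h_A$ is monotone of degree $\sigma_A.$

Otherwise, two of the labels are coaxial lines. By Lemma \ref{lem:active}, they are both inactive or both active. If they are inactive, then they have the same measure and all terms $\lambda$ vanish, so both sides are zero. If they are active, then they have the same forward endpoint, and the right hand side is zero. In this case, two of the measures $m(l_i)$ are points of one arc $I_A^+,$ and the third is either a point of that arc or is supported outside it. In both situations, $\ori(m(l_0),m(l_1),m(l_2))$ equals the sum of the three terms $\lambda.$ So the left hand side is also zero.
\end{proof}

\begin{lem} \label{lem:vertex}
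If $\ell_1,\ell_2,\ell_3$ are the lines through a triple point, then $\sigma \mapsto c_\sigma(\ell_1,\ell_2,\ell_3)$ is a local function on $\Sigma.$
\end{lem}

\begin{proof}
Write $\ell_1 = A \cap B,$ $\ell_2 = B \cap C,$ and $\ell_3 = C \cap A.$ If the lines are inactive, then they are coaxial. So they have the same measure, and $c_\sigma = 0.$

Suppose that the triple point is linked. Then the terms $\lambda$ vanish. Let $p_i = m(\ell_i).$ Using Lemma \ref{lem:overlap}, choose a point $q_i$ in the repelling arcs of $g_{\ell_i}$ for both planes through $\ell_i.$ By applying $h_A,$ $h_B,$ and $h_C,$ we see that the three chords $q_ip_i$ cross each other, and that
$$\ori(p_1,p_2,q_1) = \epsilon_B\sigma_B, \quad \ori(p_2,p_3,q_2) = \epsilon_C\sigma_C, \quad \ori(p_3,p_1,q_3) = \epsilon_A\sigma_A,$$
where the signs $\epsilon_A,\epsilon_B,\epsilon_C$ do not depend on $\sigma.$ The endpoints of three pairwise crossing chords are ordered like those of three diameters. It follows that $\ori(p_1,p_2,p_3)$ is the majority of the three displayed signs. So it only depends on $\sigma_A,$ $\sigma_B,$ and $\sigma_C.$

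Finally, suppose that the triple point is coaxial and the lines are active. By Lemma \ref{lem:active}, there is a plane $D$ that meets each $\ell_i$ in a linked triple point. Regard the six lines determined by $A,B,C,D$ as the vertices of an octahedron. Four of its faces consist of three lines lying in one plane, and the other four consist of three lines through a triple point. The sum of the cocycle $c_\sigma$ over the eight oriented faces is zero. All six lines are active, so by Lemma \ref{lem:planar} each face of the first type contributes a constant multiple of one coordinate of $\sigma.$ Three faces of the second type belong to linked triple points, and give local functions by the previous case. The remaining face is $(\ell_1,\ell_2,\ell_3).$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By Proposition \ref{prop:reduce}, it suffices to show that the right hand side of equation \ref{eqn:sum} is local. If one vertex of $\tau$ is a triple point, then all labels of $\tau$ are lines through that point. So $c_\sigma(\tau)$ is local by Lemma \ref{lem:vertex}.

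Let $Z_j$ be the sum of the terms $n_\tau\tau$ over the remaining triangles of $S_j.$ If such a triangle is lifted to a plane $A,$ then its labels are labels of $A.$ For a vertex $v$ with label $l,$ write $\mu_v = \mu_A(l)$ and $\xi_v = \xi_A(l).$ Let $\ori_\mu$ and $\ori_\xi$ be the cochains obtained by applying $\ori$ to these two assignments. By Lemma \ref{lem:planar},
$$c_\sigma(Z_j) = \sigma_j \cdot \ori_\mu(Z_j).$$
The usual subdivision of a prism shows that $\ori_\mu - \ori_\xi$ is, up to sign, the coboundary of
$$\kappa(v,w) = \ori(\mu_v,\xi_v,\xi_w) - \ori(\mu_v,\mu_w,\xi_w).$$

Since $\sum n_\tau\tau$ is a cycle, each edge $vw$ of $\partial Z_j$ lies in a double curve or in the link of a triple point. By Lemma \ref{lem:active}, its two labels are either both active lines, or are coaxial inactive lines. In the first case $\mu_v = \xi_v$ and $\mu_w = \xi_w.$ In the second case all four measures are supported on the same two points. So $\kappa(v,w) = 0$ in both cases, and
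$$c_\sigma(Z_j) = \sigma_j \cdot \ori_\xi(Z_j).$$
The number $\ori_\xi(Z_j)$ is an integer that does not depend on $\sigma.$ Hence $f$ is local.
\end{proof}

\section{Polytopes that do not occur} \label{sect:examples}

Let $p \ge 5$ be a prime. We index the coordinates of $\R^{p+4}$ by $0,1,\dots,p+3,$ and denote the standard basis by $b_0,\dots,b_{p+3}.$

\begin{defn}
Let $\Sigma_0$ be the set of sign vectors $\sigma$ such that $\sigma_0 = 1$ and exactly three of $\sigma_1,\dots,\sigma_{p+3}$ are equal to $1.$ Let $\mathbf{1} = (1,\dots,1)$ and $\Sigma = \Sigma_0 \cup \{\mathbf{1}\}.$ We define
$$\eta = \frac{1}{p}(p-3,1,\dots,1), \qquad \Lambda_p = \Z^{p+4} + \Z\eta, \qquad x_p(a) = \max_{\sigma \in \Sigma} |\sigma \cdot a|.$$
\end{defn}

Observe that
\begin{equation} \label{eqn:eta}
\sigma \cdot \eta = 0 \,\text{ for } \sigma \in \Sigma_0, \quad \text{and} \quad \mathbf{1} \cdot \eta = 2.
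\end{equation}

\begin{lem} \label{lem:count}
Every local function $F$ on $\Sigma$ satisfies
$$\sum_{\sigma \in \Sigma_0} F(\sigma) \equiv F(\mathbf{1}) \pmod{p\,\Z[1/2]}.$$
\end{lem}

\begin{proof}
Since $\sigma_0$ is constant on $\Sigma,$ we can assume that $F$ is a function of three of the coordinates $\sigma_1,\dots,\sigma_{p+3}.$ A sign pattern on these three coordinates with $i$ plus signs is taken by exactly $\binom{p}{3-i}$ elements of $\Sigma_0.$ This number is divisible by $p$ for $i \le 2,$ and is one for $i = 3.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:no}]
The span of $\Sigma_0$ contains every $b_i - b_j$ with $i,j \ge 1,$ as well as a vector whose zeroth coordinate is non-zero. So it is the hyperplane $\eta^\perp,$ and $\Sigma$ spans $\R^{p+4}.$ Thus $x_p$ is a norm. The dual unit ball of $kx_p$ has vertices $\pm k\sigma$ for $\sigma \in \Sigma.$ Each of these takes the value $\pm k$ on every $b_j,$ and an even value on $\eta$ by equation \ref{eqn:eta}. So the vertices lie in the dual lattice of $\Lambda_p$ and are congruent modulo two. This proves (1).

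Suppose that $x_M \circ \iota = kx_p,$ and let $\alpha_j = \iota(b_j).$ Then $x_M(\alpha_j) = k.$ For $\sigma \in \Sigma,$ we have $x_p(\sigma) = p+4,$ so $\sigma$ is additive. The set $\Sigma$ is full, because $\Sigma_0$ takes every sign pattern on any three of the coordinates $1,\dots,p+3.$ Applying Theorem \ref{thm:local} to the integral class $\iota(\eta),$ we see that $f(\sigma) = k\,\sigma \cdot \eta$ is local. By Lemma \ref{lem:count} and equation \ref{eqn:eta}, $p$ divides $2k.$ This proves (2).

For the last statement, equip $\Lambda_5 \oplus \Z^{n-9}$ with the norm $kx_5(a) + 2\sum|t_i|,$ where $k$ is not divisible by five. Its dual unit ball is admissible, and by (2) it is not a Thurston norm.
\end{proof}

\begin{cor} \label{cor:cube}
Suppose that $k\max_i|a_i|$ is a Thurston norm on $\Z^n.$ Then $k$ is divisible by every prime $p \ge 5$ with $\binom{p+3}{3} < n.$ In particular, the cross-polytope with vertices $\pm 2$ times the standard basis vectors is not a Thurston polytope if $n \ge 57.$
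\end{cor}

\begin{proof}
The map $a \mapsto (\sigma \cdot a)_{\sigma \in \Sigma}$ embeds $(\Lambda_p,x_p)$ isometrically into $\Z^{|\Sigma|}$ with the maximum norm, and $|\Sigma| = \binom{p+3}{3}+1.$
\end{proof}

\begin{rem}
We do not know whether every admissible polytope of dimension $3 \le n \le 8$ is a Thurston polytope.
\end{rem}

\section{Realizing a multiple of a given norm} \label{sect:realize}

In this section, we prove Theorem \ref{thm:yes}. First we construct the pieces that will be used as fillings.

\begin{lem} \label{lem:filling}
Let $H$ be a handlebody of genus at least two, and let $K \ge 0.$ Then there is an irreducible three-manifold $Q$ with incompressible boundary $\partial Q = \partial H$ such that the following hold.
\begin{enumerate}
\item $H_2(Q) = 0,$ and the maps $H_1(\partial H) \to H_1(Q)$ and $H_1(\partial H) \to H_1(H)$ have the same kernel.
\item Every connected, properly embedded, incompressible surface in $Q$ with $\chi \ge -K$ is boundary parallel.
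\end{enumerate}
\end{lem}

\begin{proof}
Take a stabilized Heegaard splitting $H = C \cup V,$ where $C$ is a compression body containing $\partial H$ and $V$ is a handlebody. Regluing by an element $\phi$ of the Torelli group of the Heegaard surface gives a manifold $Q$ that satisfies (1). By \cite{Scharlemann}, a connected essential surface $T$ bounds the distance of any Heegaard splitting by $2-\chi(T).$ So all the other properties hold once the distance exceeds $K+2.$

It is well known that Torelli elements give arbitrarily large distances; we recall the reason. Every meridian of $C$ is a meridian of a handlebody $V'$ obtained by filling $C$ along $\partial H.$ The closures of the sets of meridians of $V$ and $V'$ are nowhere dense in the space of projective measured laminations \cite{Masur}. The Torelli group is normal and contains a pseudo-Anosov element. Conjugating this by a high power of a generic pseudo-Anosov map, we can move both of its invariant laminations off the two closures. The powers of the resulting element give distances tending to infinity, by the proof of \cite[Theorem 2.7]{Hempel}.
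\end{proof}

Let $x$ be as in Theorem \ref{thm:yes}. Choose pairwise non-parallel primitive vectors $\alpha_1,\dots,\alpha_r \in \Z^n$ that include the standard basis, and such that every vertex of the unit ball of $x$ is a multiple of one of them. The hyperplanes $\alpha_j \cdot z \in \Z$ cut $\R^n$ into compact convex rational polytopes. This gives a cell decomposition of $T^n = \R^n/\Z^n,$ whose $(n-1)$-skeleton is the union of the tori $T_j = \{\alpha_j \cdot z \in \Z\}/\Z^n.$ We co-orient $T_j$ by $\alpha_j.$

\begin{defn}
The \emph{vector area} of an $(n-1)$-cell $s \subset T_j$ is
$$a(s) = \operatorname{vol}_{n-1}(s) \cdot \alpha_j/|\alpha_j|.$$
We extend $a$ linearly to cellular $(n-1)$-chains.
\end{defn}

The coordinates of $a(s)$ are signed volumes of projections of $s,$ so they are rational. By the divergence theorem, $a$ vanishes on the boundary of every $n$-cell. Furthermore, $a(T_j) = \alpha_j,$ since $T_j$ has volume $|\alpha_j|.$ So $a$ induces an isomorphism $H_{n-1}(T^n) \cong \Z^n.$

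We now build a three-manifold $N$ modelled on the $(n-1)$-skeleton. Let $d_s$ be the number of facets of the polytope $s.$ Choose $k_0$ such that $k_0x(a(s))$ is an even integer not less than $2d_s$ for every $s,$ and let $k$ be a positive multiple of $k_0.$ Then there is a connected oriented surface $F_s$ of positive genus, with two boundary components for each facet of $s,$ such that
\begin{equation} \label{eqn:pages}
-\chi(F_s) = kx(a(s)).
\end{equation}
For each $(n-2)$-cell $t,$ let $D_t$ be a small oriented disk normal to $t.$ It meets the $(n-1)$-skeleton in at least two diameters, and the radii correspond to the ways in which $t$ is a facet of a cell $s.$ Take two copies of the solid torus $D_t \times S^1.$ For each radius, glue the two corresponding annuli of $\partial F_s \times [-1,1]$ to the two solid tori, along $J \times S^1,$ where $J \subset \partial D_t$ is a short arc around the end of the radius. We match the direction of $[-1,1]$ with the co-orientation of $s,$ and choose the direction of the circle such that the resulting manifold $N$ is oriented.

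\begin{lem} \label{lem:book}
The manifold $N$ is connected and irreducible. Its boundary is incompressible, and consists of surfaces of genus at least two. The correspondence $\sum n_sF_s \mapsto \sum n_sa(s)$ induces an isomorphism from the cokernel of $H_2(\partial N) \to H_2(N)$ onto $\Z^n.$ Under it, $\alpha_j$ is represented by a closed embedded surface in $N$ with $\chi_- = kx(\alpha_j).$
\end{lem}

\begin{proof}
The boundary circles of the $F_s$ are longitudes of the solid tori. The sign of such a longitude records whether the co-orientation of $s$ runs clockwise or counterclockwise around $D_t.$ Hence $H_2(N)$ consists of those sums $\sum n_sF_s$ for which $\sum n_ss$ is a cellular cycle.

Any two facets of a convex polytope of dimension $n \ge 2$ can be joined by a sequence of facets meeting along $(n-2)$-faces. It follows that $N$ is connected, and that $\partial N$ has one component for each $n$-cell. This component represents the cellular boundary of the $n$-cell, which gives the claimed isomorphism. It is a union of annuli and copies of the $F_s,$ so it has genus at least two.

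The gluing annuli are incompressible. They are also boundary incompressible, since each of them joins the top of a product $F_s \times [-1,1]$ to its bottom, and each solid torus meets at least four of them. The usual innermost circle and outermost arc argument shows that $N$ is irreducible and $\partial N$ is incompressible.

Finally, $T_j$ meets each $D_t$ in at most one diameter. So the surfaces $F_s \times \{0\}$ for $s \subset T_j,$ together with the products of these diameters with $S^1,$ form a closed embedded oriented surface. The vectors $a(s)$ for $s \subset T_j$ are positive multiples of $\alpha_j$ that sum to $\alpha_j.$ By equation \ref{eqn:pages}, our surface has $\chi_- = kx(\alpha_j).$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:yes}]
For each facet of the unit ball of $x,$ choose a vector of $\Z^n$ in the interior of the cone over it. Let $\mathcal{B}$ be the set of these vectors, and let $K$ be the maximum of $kx$ on $\mathcal{B}.$

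The kernel $L$ of $H_1(\partial N;\Q) \to H_1(N;\Q)$ is a Lagrangian subspace. Choose a geometric symplectic basis on each component of $\partial N.$ Every Lagrangian subspace is transverse to one that is spanned by basis vectors, one from each dual pair; see \cite[Section 41]{Arnold}. So we can select one curve from each pair such that the span of the selected curves meets $L$ trivially. On each component of $\partial N,$ the selected curves are the meridians of a handlebody. Apply Lemma \ref{lem:filling} to these handlebodies and to $K,$ and let $M$ be the closed manifold obtained by filling $N$ with the resulting pieces $Q_i.$ It is irreducible, and $\partial N$ is incompressible in it.

By construction, the map $H_1(\partial N) \to H_1(N) \oplus \bigoplus H_1(Q_i)$ is injective, and $H_2(Q_i) = 0.$ So the Mayer--Vietoris sequence identifies $H_2(M)$ with the cokernel of $H_2(\partial N) \to H_2(N),$ which is $\Z^n$ by Lemma \ref{lem:book}. The same lemma gives $x_M(\alpha_j) \le kx(\alpha_j).$ Thus $x_M \le kx$ at every vertex of the unit ball of $x,$ and by convexity everywhere.

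\begin{claim} \label{claim:push}
Let $T \subset M$ be a closed incompressible surface without sphere components, such that $-\chi(T) \le K.$ Then $T$ can be isotoped into $N$ such that it meets the gluing annuli in core circles.
\end{claim}

\begin{proof}
Isotope $T$ to meet $\partial N$ in as few curves as possible. These curves are essential in $T.$ So each component of $T \cap Q_i$ is incompressible and has $\chi \ge -K,$ hence it is boundary parallel. If some such component had non-empty boundary, then pushing an outermost one into $N$ would reduce the number of curves. So they are all closed, and we can push them into $N.$ Finally, inessential circles on the gluing annuli can be removed because $T$ is incompressible and $N$ is irreducible.
\end{proof}

Let $\beta \in \mathcal{B},$ and let $T$ be an incompressible norm minimizing surface without sphere components that represents $\beta.$ Then $-\chi(T) \le kx(\beta) \le K,$ so we can position $T$ as in Claim \ref{claim:push}. Write $[T] = \sum n_sF_s$ in $H_2(N).$ The gluing annuli cut $T$ into pieces with $\chi \le 0.$ The part $T_s$ of $T$ in $F_s \times [-1,1]$ projects properly to $F_s$ with degree $n_s,$ so $-\chi(T_s) \ge -|n_s|\chi(F_s).$ Using equation \ref{eqn:pages} and the triangle inequality,
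$$x_M(\beta) = -\chi(T) \ge \sum_s |n_s|\,kx(a(s)) \ge kx\Big(\sum_s n_sa(s)\Big) = kx(\beta).$$
On the cone over a facet, $x_M - kx$ is a non-positive convex function that vanishes at an interior point. So it vanishes on the whole cone, and $x_M = kx.$

It remains to show that $M$ is hyperbolic. Position an incompressible torus as in Claim \ref{claim:push}. It meets each $F_s \times [-1,1]$ in incompressible annuli whose boundary lies in $\partial F_s \times [-1,1].$ Since $\chi(F_s) < 0,$ these are parallel into the gluing annuli. So the torus can be isotoped into one of the solid tori, which is absurd. Hence $M$ is a closed atoroidal Haken manifold, and it is hyperbolic by Thurston's hyperbolization theorem.
\end{proof}

\begin{rem}
Applied to the lattice $\Lambda_p,$ Theorems \ref{thm:no} and \ref{thm:yes} show that $kx_p$ is a Thurston norm for infinitely many $k,$ all of them divisible by $p.$ In particular, Theorem \ref{thm:yes} cannot be extended to all sufficiently large even $k,$ even when $x$ is integral.
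\end{rem}

\end{document}
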